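\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\Kr}{\operatorname{Kr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\dd}{\operatorname{d}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
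\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}

\title[A Kuznetsov sum and the symmetric square]{On a certain Kuznetsov sum and the symmetric square $L$-function twisted by a holomorphic cusp form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Takeda determined the possible poles of the incomplete symmetric square $L$-function of $\GL(r)$ twisted by a Hecke character. We replace the character by a cusp form on $\GL(2)$. For a Maass form on $\GL(r)$ of any level over a totally real field, and a holomorphic newform which is a principal series at every finite place, we show that the incomplete twisted symmetric square $L$-function is meromorphic on $\C$ and holomorphic for $\Re(s)>1-\delta$. Here $\delta>0$ depends only on $r$ and the degree of the field. The Ramanujan conjecture is not assumed.
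\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a totally real number field with adele ring $\A$, and let $\pi$ and $\tau$ be unitary cuspidal automorphic representations of $\GL_r(\A)$ and $\GL_m(\A)$, where $r\geq2$. Fix a finite set $S$ of places, containing the real ones, outside of which both are unramified. In terms of the Satake parameters $\alpha_{v,i}$ of $\pi_v$ and $\beta_{v,l}$ of $\tau_v$, put
\[
L^S(s,\pi,Sym^2\otimes\tau)=\prod_{v\notin S}\prod_{i\leq j}\prod_{l=1}^m
\frac{1}{1-\alpha_{v,i}\alpha_{v,j}\beta_{v,l}q_v^{-s}}.
\]
These are the $L$-functions which the converse theorem requires for the automorphy of the symmetric square of $\pi$.

For $m=1$, and over any number field, Takeda (\cite{T1,T2}) proved holomorphy away from possible simple poles at $s=0$ and $s=1$. His proof extends the integral representation of Shimura (\cite{Shi}), Gelbart and Jacquet (\cite{GJ}), and Bump and Ginzburg (\cite{BG}). The complete untwisted $L$-function was treated by Grbac (\cite{Gr}) by means of Arthur's classification. For $m=2$, the case $r=2$ follows from \cite{GJ}, and for $r=3$ the Langlands-Shahidi method on $F_4$ gives meromorphic continuation (\cite{Sh}). That method does not apply to $m=2$ and $r\geq4$, and we know of no integral representation there.

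This paper treats $m=2$ and all $r$. We impose the following conditions on $\tau$.
\begin{enumerate}
\item[(H1)] Each real component of $\tau$ is in the discrete series, and each finite component is induced from a pair of unitary characters.
\item[(H2)] For every totally real finite extension $K/F$ there is a cuspidal representation $\tau_K$ of $\GL_2(\A_K)$ which is the base change of $\tau$ at every place.
\end{enumerate}
Dieulefait (\cite[Theorem 1.2]{Di}) proved that every classical newform of weight at least $2$ has a base change to every totally real field; the compatibility at all places follows from \cite{Ca,Ta}. Hence (H2) holds whenever $\tau$ comes from such a newform, up to a twist by a unitary Hecke character of $F$. In particular both conditions hold for all eigenforms of level one and all their twists. Our main result (Theorem \ref{T:main}) is the following.

\begin{Thm*}
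Assume that $\pi$ is spherical at the real places and that $\tau$ satisfies {\rm(H1)} and {\rm(H2)}. Then $L^S(s,\pi,Sym^2\otimes\tau)$ is meromorphic on $\C$. It is holomorphic for $\Re(s)>1-\delta$, where $\delta>0$ depends only on $r$ and $[F:\Q]$, and it has no zero with $\Re(s)>1$.
\end{Thm*}

One expects this $L$-function to be entire. We have not been able to prove that, and we do not prove a functional equation. Note that Rankin-Selberg estimates give absolute convergence of the Euler product only for $\Re(s)>\frac32$, so the holomorphy is not formal even for $\Re(s)>1$.

The input from automorphic forms is the next result (Theorem \ref{T:entire}). In it $F'$ is a totally real \'etale quadratic $F$-algebra and $\As$ is the Asai representation. For $F'=F\times F$ this is the tensor product.

\begin{Thm*}
Let $\Pi$ be a unitary cuspidal representation of $\GL_n(\A_{F'})$ (resp. $\GL_n(\A)$) which is spherical at the real places, and let $\tau$ be as above. Then $L^S(s,\Pi,\As\otimes\tau)$ (resp. $L^S(s,\Pi,\wedge^2\otimes\tau)$) is entire for $S$ large enough.
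\end{Thm*}

This expresses the twisted symmetric square as a quotient of entire functions, but says nothing about its poles. To remove them we apply the Asai case to quadratic base changes of $\pi$. A pole then forces a zero common to infinitely many quadratic twists of the exterior square. A zero-density argument, and the Asai case again, carry this zero up the cyclotomic $\mathbb Z_2$-tower, where orthogonality of characters rules it out.

To prove the second theorem we insert the Dirichlet coefficients of the $L$-function into the Kuznetsov formula. If $\tau$ were an Eisenstein series, the $L$-function would be a product of two integrals of Jacquet and Shalika (\cite{JS}), Flicker (\cite{Fl}), or Bump and Friedberg (\cite{BF}). We run their unfolding backwards on both sides of the kernel at once. Each step turns out to be a Voronoi formula for $\GL_2$ over an \'etale algebra, and so still makes sense for cuspidal $\tau$. By working with positive definite matrices at the real places we meet only totally real algebras, and no boundary terms.

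Several ideas are borrowed. Sequences of Fourier transforms on Kloosterman integrals, and their comparison with Hermitian matrices, are due to Jacquet (\cite{Ja}). Their use for $L$-functions is developed by Sakellaridis (\cite{Sa}), and Deng and Wu (\cite{DW}) derive the functional equation of the symmetric square on $\GL_2$ from a trace formula. The action of the Weil representation on orbital integrals is modelled on \cite{Zh,BP}. Formula \eqref{E:cos} is a Bessel identity of the kind studied in \cite{FLO}, and Lemma \ref{L:density} uses the Hal\'asz-Montgomery method (\cite{Mo}).

The paper is organized as follows. Section 2 contains the linear algebra, and Section 3 recalls the Voronoi formula. In Section 4 we construct the local functions, and in Section 5 we prove that the Kuznetsov sum decays rapidly. Section 6 deduces the second theorem above, and Section 7 the first.

\quad

\begin{center}{\bf Notations}\end{center}

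We fix a non-trivial character $\psi$ of $F\backslash\A$. For a totally real \'etale algebra $K$, we write $K^+$ for its totally positive elements. Schwartz spaces are denoted by $\cS$; at real places these are the Schwartz functions of semi-algebraic geometry. For an invertible matrix $g$ over a local algebra, $\|g\|$ is the largest absolute value of an entry of $g$ or $g^{-1}$. A Dirichlet character is viewed as a Hecke character of any number field through the norm.

The letter $C$ denotes a positive constant, not always the same, which depends only on the rank, on $[F:\Q]$, and on the parameter $c$ of Section 4. Implied constants may depend on all the fixed data.

\section{\bf Jacobi matrices and totally real algebras}

\subsection{\bf The groups}
We treat two cases together.
\begin{enumerate}
\item[(I)] $F'$ is a totally real \'etale quadratic $F$-algebra, $\vartheta$ is its non-trivial automorphism, and $\epsilon\in F'^\times$ satisfies $\vartheta\epsilon=-\epsilon$. Here $n\geq1$.
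\item[(II)] $F'=F$, $\epsilon=1$, and $\vartheta$ is conjugation by $\diag(1,-1,1,\dots)$. Here $n\geq2$.
\end{enumerate}
Let $G_k=\operatorname{Res}_{F'/F}\GL_k$, embedded in the upper left corner of $G=G_n$, and let $H_k=G_k^\vartheta$. In Case I, $H_k=\GL_k$ and we put $\dd=\det$. In Case II, $H_k$ is the product of the general linear groups on the odd and on the even basis vectors, and $\dd$ is the determinant of the odd block. Let $P_k\subseteq H_k$ consist of the matrices with last row $e=(0,\dots,0,1)$.

Let $V_k$ be the space of columns $F'^k$, and put $n(v)=\left(\begin{smallmatrix}I_k&v\\&1\end{smallmatrix}\right)$. The action of $\vartheta$ on $n(V_k)$ gives an eigenspace decomposition $V_k=V_k^+\oplus V_k^-$. Thus $V_k^-=\epsilon F^k$ in Case I, while in Case II it is spanned by the basis vectors of index $k,k-2,\dots$. Let $W_k$ be the space of $F$-linear forms on $V_k/V_k^+$, with its right action of $H_k$. Let $\ell_k\in W_k$ be $\epsilon^{-1}$ times the last coordinate of the $V_k^-$-component. Its stabilizer is $P_k$.

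Let $U_k$ be the unipotent radical of the standard parabolic subgroup of $G$ of type $(k,1,\dots,1)$, and put $Q_k=P_kU_k$. Then $Q_1$ is the maximal unipotent subgroup $N$, and for $k<n$
\[
U_k=U_{k+1}\,n(V_k),\qquad Q_{k+1}=U_{k+1}\,n(V_k^+)\,H_k.
\]
We use the generic character $\psi_N(u)=\psi(\sum_{k<n}\ell_k(u^{(k)}))$, where $u^{(k)}$ consists of the first $k$ entries of column $k+1$.

\subsection{\bf The orbits}
Let $y\in G_k(F)$ be symmetric and totally positive definite, and put $h\cdot y=hy\,{}^th$. Write $y=y^++y^-$ with $\vartheta y^\pm=\pm y^\pm$. Then $y^+$ is totally positive definite, and
\[
B_y=\epsilon^{-1}y^-(y^+)^{-1}
\]
has entries in $F$. It is self-adjoint for the form $y^+$ on rows and for the form $(y^+)^{-1}$ on columns. Moreover $B_{h\cdot y}=hB_yh^{-1}$ for $h\in H_k(F)$. For $a_i\in F'$ define the Jacobi matrix
\[
y(a)=\diag(a_1,\dots,a_k)+\epsilon\sum_{i<k}(E_{i,i+1}+E_{i+1,i}),
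\]
where the $E_{i,j}$ are the matrix units. We only consider those $a$ for which $y(a)$ is totally positive definite. Then $B_{y(a)}$ is tridiagonal with non-zero entries next to the diagonal, so $e$ and ${}^te$ are both cyclic for it.

\begin{Lem}\label{L:Jacobi}
If $e$ (resp. ${}^te$) is cyclic for $B_y$, then $y=p\cdot y(a)$ (resp. $y={}^tp\cdot y(a)$) for a unique $p\in P_k(F)$ and a unique $a$. The same holds over $F\otimes\R$, with $p$ continuous in $y$.
\end{Lem}
\begin{proof}
This is the Lanczos algorithm. Orthogonalize $e,eB_y,\dots,eB_y^{k-1}$ for $y^+$, and take the resulting vectors as the rows, from the bottom up, of a matrix. This matrix lies in $P_k(F)$, because in Case II the vector $eB_y^j$ is supported on indices of the parity of $k-j$. It makes $y^+$ diagonal and $y^-$ tridiagonal, with non-zero entries next to the diagonal. A unique diagonal element of $P_k(F)$ makes these entries equal to $\epsilon$.

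An element of $P_k(F)$ carrying $y(a)$ to $y(a')$ preserves the flag defined by the $eB^j$, so it is triangular. Since $y(a)^+$ and $y(a')^+$ are diagonal, it is diagonal, and hence trivial. For ${}^te$ use columns and $(y^+)^{-1}$.
\end{proof}

Fix $y=y(a)$ and put $B=B_y$. Let $K$ be the algebra of $\vartheta$-fixed matrices commuting with $B$. It is $F[B]$ in Case I and $F[B^2]$ in Case II. Write $\Nm=\Nm_{K/F}$.

\begin{Lem}\label{L:fibre}
{\rm(a)} The algebra $K$ is \'etale and totally real, and $\xi\mapsto\ell_k\xi$ is an isomorphism $K\to W_k$. For $\xi\in K^\times$ we have $\xi y=y\,{}^t\xi$ and $\dd(\xi)=\Nm\xi$. The quadratic form $\xi\mapsto(\xi^2)_{kk}$ on $K$ is totally positive definite.

{\rm(b)} For $\xi\in K^+$ write $\xi y=p\cdot y(a')={}^tp'\cdot y(a'')$ as in Lemma \ref{L:Jacobi}. Then $\dd(p)$ and $\dd(p')$ are totally positive. Each of the maps $\xi\mapsto a'$ and $\xi\mapsto a''$ is a bijection from $K^+$ onto the set of $b$ such that $B_{y(b)}$ and $B$ have the same characteristic polynomial.
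\end{Lem}
\begin{proof}
(a) The first assertions hold because $B$ is self-adjoint and $e$ is cyclic. In Case II the odd block is $V_k^-$ if $k$ is odd. If $k$ is even then $B$ is invertible and identifies the two blocks as $K$-modules. This gives $\dd(\xi)=\Nm\xi$. Finally $y^+$ is diagonal, so $(\xi^2)_{kk}\,y^+_{kk}=(e\xi)y^+\,{}^t(e\xi)$.

(b) The set $(K\otimes\R)^+$ is connected and $p=p'=1$ at $\xi=1$, which gives the positivity. If $B_{y(b)}$ has the characteristic polynomial of $B$, matching the two cyclic bases gives a unique $p\in P_k(F)$ with $B_{p\cdot y(b)}=B$. The totally positive definite $y'$ with $B_{y'}=B$ are exactly the $\xi y$ with $\xi\in K^+$; indeed one takes $\xi=y'^+(y^+)^{-1}$. This proves the claim for $a'$, and $a''$ is treated in the same way with columns.
\end{proof}

For $a\in F'^n$ put
\[
x_k(a)=\diag(y(a_1,\dots,a_k),a_{k+1},\dots,a_n),\qquad v_a=\epsilon a_{k+1}^{-1}\,{}^te\in V_k,
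\]
with $a_{n+1}=1$. Let $\cY_k$ be the set of $a$ for which $x_k(a)$ is totally positive definite. For $k<n$ we have
\begin{equation}\label{E:shift}
n(v_a)\cdot x_k(a)=x_{k+1}(a^\sharp),
\end{equation}
where $a^\sharp$ is obtained by adding $\epsilon^2/a_{k+1}$ to $a_k$. Hence $a\mapsto a^\sharp$ is a bijection $\cY_k\to\cY_{k+1}$.

\section{\bf The Weil representation and the Voronoi formula}

From now on $\tau$ satisfies (H1) and (H2). Let $E_v=\C$ for $v$ real and $E_v=F_v\times F_v$ for $v$ finite, with conjugation $z\mapsto\bar z$. By (H1), $\tau_v$ is the representation attached to a unitary character $\mu_v$ of $E_v^\times$. The $E_v$ do not come from a global algebra. However, the central character of $\tau$ is automorphic, so
\begin{equation}\label{E:product}
\prod_v\mu_v(\xi)=1\qquad(\xi\in F^+).
\end{equation}

Let $K$ be a totally real \'etale $F$-algebra. Let $t:K\to F$ be a linear form with $t(\xi^2)$ totally positive definite, and put $\psi_K=\psi\circ t$. Let $\TT_v=\{u\in K\otimes E_v:u\bar u=1\}$, and give its maximal compact subgroup volume $1$. For $\phi\in\cS(K\otimes E_v)$ define
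\[
\cW_\phi(z\bar z)=|\Nm(z\bar z)|_v^{1/2}\int_{\TT_v}\phi(zu)\mu_v(\Nm(zu))\,du,\qquad
\cF\phi(z)=\int\phi(z')\psi_K(z'\bar z+\bar z'z)\,dz'.
\]
Here $z$ is invertible in the first formula, and $dz'$ is self-dual.

\begin{Prop}\label{P:Voronoi}
Assume that $\phi_v$ is the characteristic function of the maximal order for almost all $v$. Then
\[
\sum_{\xi\in K^+}\prod_v\cW_{\phi_v}(\xi)=\gamma\sum_{\xi\in K^+}\prod_v\cW_{\cF\phi_v}(\xi),
\]
where $\gamma$ is a fourth root of unity depending only on $\psi$ and $[K:F]$.
\end{Prop}
\begin{proof}
By \cite[\S\S1, 3, 5]{JL}, the function $\cW_{\phi_v}$, extended by zero at the real places, is a smooth vector in the Kirillov model of $\tau_{K,v}$ for $\psi_K$. The element $w=\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)$ sends it to $\gamma_v\cW_{\cF\phi_v}$, where $\gamma_v$ is the Weil index. At finite places $\gamma_v=1$. At real places the quadratic form $t(z\bar z)$ is positive definite, so $\gamma_v$ depends only on $\psi_v$ and $[K:F]$. By (H2), applied to each factor of $K$, the two sides are the values of one cusp form on $\GL_2(\A_K)$ at $1$ and at $w$.
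\end{proof}

\section{\bf Local functions and their orbital integrals}

In this section we fix a place of $F$ and drop it from the notation where possible. On $E$ we use the absolute value $|z|=|z\bar z|_v$, the character $\psi\circ\operatorname{tr}$, still written $\psi$, and the self-dual measure. The group $G(E)$ acts by $g\cdot x=gx\,{}^t\bar g$ on the set $\cH$ of Hermitian elements of $G(E)$. At a real place we keep in $\cH$ only the totally positive definite elements. At a finite place $\cH=G(F_v)$, with $(g_1,g_2)\cdot x=g_1x\,{}^tg_2$, and we give $G(\cO_E)$ volume $1$. For diagonal $t$ put
\[
\Kl f(t)=\int_{N(E)}f(u\cdot t)\psi_N(u)^{-1}\,du.
\]

\subsection{\bf Chains}
Define characters $\nu_k$ of $H_k(E)$ by
\[
\nu_n(h)=\mu(\dd h)|\dd h|^{c_1}|\det h|^{c_2},\qquad
\nu_k(h)=\nu_{k+1}(h)\,|\det(h|V_k^-)|.
\]
For $z\in E^\times$ put $\nu_i^\flat(z)=\nu_i(\diag(I_{i-1},z))|z|^{-\dim V_{i-1}^-}$. Apart from the contribution of $\nu_n$, the exponent of $|z|$ here is $n+1-2i$ in Case I and $\lceil\frac{n-i}2\rceil-\lceil\frac{i-1}2\rceil$ in Case II. The latter differs from $\frac{n+1-2i}2$ by a function of the parity of $i$. Fix a real number $c$, with $c=0$ in Case I. We can then choose real $c_1,c_2$, independent of the place, so that
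\begin{equation}\label{E:flat}
\prod_i\nu_i^\flat(t_i)=\delta_0^{1/2}(t)\mu(\dd t)\prod_i|t_i|^{(-1)^{i+1}c}
\qquad(t=\diag(t_i),\ t_i\in E^\times),
\end{equation}
where $\delta_0$ is the modulus character of the Borel subgroup of $G(E)$.

A \emph{chain} is a sequence of functions $\varphi_k$ on $G(E)\times W_k(E)$, for $1\leq k\leq n$, which are Schwartz in the second variable and satisfy
\begin{align}
\label{E:equi}\varphi_k(u\,n(v)hg,w)&=\psi_N(u)\psi(wv)\nu_k(h)\varphi_k(g,wh),\\
\label{E:link}\varphi_{k+1}(g,\ell_{k+1})&=\int_{W_k(E)}\varphi_k(g,w)\,dw\qquad(k<n).
\end{align}
Here $u\in U_{k+1}(E)$, $v\in V_k(E)$ and $h\in H_k(E)$, and $u$ and $v$ are omitted if $k=n$. We put
\[
\Phi_k(g)=\varphi_k(g,\ell_k),\qquad
\hat\varphi_k(g,v)=\int\varphi_k(g,w)\psi(wv)\,dw,\qquad
\Phi'_n(g)=\hat\varphi_n({}^tg^{-1},\epsilon\,{}^te).
\]
Then $\Phi_k$ transforms under $Q_k(E)$ by $\psi_N\nu_k$, and $\Phi'_n$ transforms under $Q_n(E)$ by a character. For $k<n$ we have $\hat\varphi_k(g,v)=\Phi_{k+1}(n(v)g)$.

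For a function $\beta$ on $G(E)$ put $\beta^\psi(g)=\int_{N(E)}\beta(ug)\psi_N(u)^{-1}du$. We call a finite place \emph{good} if $2$ and $\epsilon$ are units there, and $F'/F$, $\psi$ and $\mu$ are unramified.

\begin{Lem}\label{L:chains}
{\rm(a)} For every $\beta\in\cS(G(E))$ there is a chain with $\Phi_1=\beta^\psi$, in which $\Phi_k$ is Schwartz modulo $Q_k(E)$ and $g\mapsto\varphi_k(g,\cdot)$ is Schwartz modulo $(H_kU_k)(E)$.

{\rm(b)} At a good place, with $\mu=(\mu_1,\mu_2)$, there is a chain with $\Phi_1=(b_1\otimes b_2)^\psi$. Here $b_j$ is the formal series in the spherical Hecke algebra of $G(F_v)$, graded by $|\det|$, whose Satake transform at $\sigma$ is
\[
L(0,\sigma,\As\otimes\mu_j)\quad\text{in Case I},\qquad
L(c,\sigma\otimes\mu_j)L(0,\sigma,\wedge^2\otimes\mu_j)\quad\text{in Case II}.
\]
\end{Lem}
\begin{proof}
(a) Given $\Phi_k$, put $\varphi_k(g,\ell_kh)=\nu_k(h)^{-1}\Phi_k(hg)$, extend it by zero off the open orbit $\ell_kH_k(E)$, and define $\Phi_{k+1}$ by \eqref{E:link}. The Schwartz induction from $Q_k$ to $H_kU_k$ is the Schwartz space of that orbit, which embeds in $\cS(W_k(E))$. The Fourier transform identifies the latter with $\cS(V_k^-(E))$, which is the Schwartz induction from $Q_{k+1}$ to $H_kU_k$. Now induce in stages to $G$ (see \cite{CS} for real places).

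(b) Let $g=u\,n(v)\diag(h,t_{k+1},\dots,t_n)g_0$, with $u,v,h$ as in \eqref{E:equi}, $t_i\in E^\times$ and $g_0\in G(\cO_E)$. Put $t_{n+1}=1$ and
\[
\varphi_k(g,w)=\psi_N(u)\psi(wv)\nu_k(h)\mathbf 1(wh/t_{k+1})\prod_{i>k}\nu_i^\flat(t_i)\mathbf 1(t_i/t_{i+1}),
\]
where $\mathbf 1$ is the indicator of integrality. Put $\varphi_k(g,w)=0$ for all other $g$. The integrality conditions make this well defined. Integration over $w$ gives the factor $|t_{k+1}|^{\dim V_k^-}|\det(h|V_k^-)|^{-1}$, and the condition that $t_{k+1}h^{-1}v^-$ be integral. Under this condition $n(v^-)$ can be absorbed in $g_0$. The Iwasawa decomposition of $H_{k+1}(E)$ now gives \eqref{E:link}.

Thus $\Phi_1$ is supported on the sets $N(E)tG(\cO_E)$ with $t$ dominant and integral, and $\Phi_1(t)$ is given by \eqref{E:flat}. The map $b\mapsto b^\psi$ is a bijection from the spherical Hecke algebra onto the compactly supported spherical Whittaker functions. By Shintani's formula, the Satake transform of $b_j$ is therefore a sum of Schur functions $s_\lambda$ of the Satake parameters. With $z=\mu_j(\varpi_v)$, it is $\sum s_\lambda(\alpha)s_\lambda(\alpha')z^{|\lambda|}$ in Case I if the place splits in $F'$, and $\sum s_\lambda(\alpha)z^{|\lambda|}$ if it is inert. In Case II it is
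\[
\sum_\lambda s_\lambda(\alpha)(zq_v^{-c})^{\lambda_1+\lambda_3+\cdots}(q_v^{c})^{\lambda_2+\lambda_4+\cdots}
=\prod_i(1-\alpha_izq_v^{-c})^{-1}\prod_{i<j}(1-\alpha_i\alpha_jz)^{-1}.
\]
These are the unramified computations of \cite{JS}, \cite{Fl} and \cite{BF}.
\end{proof}

\begin{Lem}\label{L:size}
For the above chains at a finite place there is $R\geq1$ with the following properties. Each $\Phi_k$ is supported on elements $m\,t\,g_0$, where $m\in Q_k(E)$, $\|g_0\|\leq R$, and $t=\diag(I_{k-1},t_k,\dots,t_n)$ with $t_i\in\cO_E$. Also $|\Phi_k(g)|\leq(R\|g\|)^C$. The same holds for $\Phi'_n$.

For the chain in {\rm(b)} one can take $R=1$. For the chain in {\rm(a)}, if $\tau$ is twisted by a Dirichlet character modulo $q$, one can take $R\ll|q|_v^{-C}$. The implied constant is $1$ if the place was good before twisting and $\beta$ is the characteristic function of $G(\cO_E)$.
\end{Lem}
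\begin{proof}
For (b) this is read off from the formula. For (a), suppose it holds for $\Phi_k$ with $t=1$, and let $\|g\|\leq R$. On the support of $\varphi_k(g,\cdot)$, both components of $w$ have size between $R^{-C}$ and $R^C$. All the $\Phi_k$ are right invariant under one compact open subgroup $J$. So $\varphi_k(g,\cdot)$ is invariant under $gJg^{-1}\cap\ker\nu_k$, and hence under translation by a ball of radius $\gg(|q|_v/R)^C$. Its Fourier transform therefore has support and size $\ll(R/|q|_v)^C$. This gives the claim for $\Phi_{k+1}$, again with $t=1$. For $k=n$ it gives the claim for $\Phi'_n$, by the Iwasawa decomposition of $H_n(E)$.
\end{proof}

\subsection{\bf Orbital integrals}
Fix one of these chains and $f\in\cS(\cH)$, and put
\[
\Psi_k(x)=\int_{G(E)}\Phi_k(g)f(g^{-1}\cdot x)\,dg,\qquad
\hat\Psi_k(x,v)=\int_{G(E)}\hat\varphi_k(g,v)f(g^{-1}\cdot x)\,dg.
\]
Define $\Psi'_n$ in the same way from $\Phi'_n$ and the function $x\mapsto f({}^tx^{-1})$. If $\Phi_1=\beta^\psi$, then $\Psi_1=\Kl(\beta*f)$ on diagonal matrices. We also have
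\begin{equation}\label{E:hat}
\hat\Psi_k(x,v)=\Psi_{k+1}(n(v)\cdot x)\quad(k<n),\qquad
\hat\Psi_n(x,\epsilon\,{}^te)=\Psi'_n({}^tx^{-1}).
\end{equation}

Let $a\in\cY_k$ and $x=x_k(a)$, and let $K$ be the algebra attached to $y=y(a_1,\dots,a_k)$. Take $t(\xi)=\ell_k(\xi v_a)$ in Section 3. This is allowed, since it is a totally positive multiple of $\xi_{kk}$. We write $\doteq$ for equality up to a factor whose product over all places is $1$.

\begin{Prop}\label{P:local}
There is $\phi\in\cS(K\otimes E)$ such that for all $\xi\in K^+$
\[
\Psi_k(\xi x)\doteq\cW_\phi(\xi),\qquad\hat\Psi_k(\xi^{-1}x,v_a)\doteq\cW_{\cF\phi}(\xi).
\]
For the chain of Lemma \ref{L:chains}{\rm(b)} and $f$ the characteristic function of $G(\cO_v)$, at almost all places $\phi$ is the characteristic function of the maximal order.
\end{Prop}
\begin{proof}
The matrix $\vartheta(y)y^{-1}=(1-\epsilon B)(1+\epsilon B)^{-1}$ has distinct eigenvalues. Hence the $(H_kU_k)(E)$-orbit of $x$ is closed, with stabilizer $\TT$. At a finite place it follows that $g\mapsto\varphi_k(g,\cdot)f(g^{-1}\cdot x)$ has compact support modulo $\TT$. For the chain in (b) one uses here that the valuations of the integral elements $t_i$ are bounded in terms of the lower right minor of $x$ of size $n-k$.

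Choose $\omega\in C_c^\infty(G(E))$ with $\int_{\TT}\omega(ug)\,du=1$ on this support. At a real place $\TT$ is compact and $f(g^{-1}\cdot x)$ is Schwartz in $g$, and we take $\omega=1$. Put
\[
\phi(z)=\int_{G(E)}\omega(g)\varphi_k(g,\ell_kz)f(g^{-1}\cdot x)\,dg.
\]
Write $\xi=z\bar z$, so that $\xi x=z\cdot x$ and $\xi^{-1}x=\bar z^{-1}\cdot x$. On $\TT$ we have $\nu_k=\mu\circ\Nm$. So \eqref{E:equi} gives
\begin{align*}
\Psi_k(\xi x)&=\nu_k(z)\int_{\TT}\phi(zu)\mu(\Nm u)\,du,\\
\hat\Psi_k(\xi^{-1}x,v_a)&\doteq\nu_k(\bar z)^{-1}|\Nm\xi|_v\int_{\TT}\cF\phi(zu)\mu(\Nm u)\,du.
\end{align*}
The factor suppressed in the second line is the ratio of $dw$ to the self-dual measure, which is the absolute value of an element of $F^\times$. Since $\mu(\Nm\bar z)^{-1}=\mu(\Nm z)\mu(\Nm\xi)^{-1}$, the first claim follows from \eqref{E:product} and the product formula.

At almost all places the minors of $x$ are units, which forces the $t_i$ to be units. The orbit is closed and its stabilizer is connected. So, by the lemmas of Lang and Hensel, at almost all places its integral points form one orbit of $(H_kU_k)(\cO_E)$. The support above is then $\TT\,G(\cO_E)$, and we take for $\omega$ the characteristic function of $G(\cO_E)$.
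\end{proof}

\section{\bf The Kuznetsov sum}

Let $S$ be a finite set of places outside of which all places are good. Fix $f_v\in\cS(\cH_v)$ for all $v$, spherical for $v\notin S$ and equal to the characteristic function of $G(\cO_v)$ for almost all $v$. Fix also $\beta_v\in\cS(G(E_v))$ for $v\in S$.

Let $\chi$ be an even Dirichlet character modulo $q$, and replace $\tau$ by $\tau\otimes\chi$. At the places of $S_\chi=S\cup\{v\mid q\}$ we use the chain of Lemma \ref{L:chains}(a), taking for $\beta_v$ the characteristic function of $G(\cO_{E_v})$ if $v\notin S$. Elsewhere we use the chain of Lemma \ref{L:chains}(b). For $X>0$ replace $f_v(x)$ by $f_v(x/X)$ at every real place. Now let $\Psi_k$, $\hat\Psi_k$ and $\Psi'_n$ denote the products of the local functions, and put
\[
\Sigma_k(X)=\sum_{a\in\cY_k}\Psi_k(x_k(a)).
\]
The sum $\Sigma_1$ is a sum of Kloosterman integrals over the totally positive diagonal matrices. This section proves the following.

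\begin{Thm}\label{T:decay}
For $X\geq1$ and every $\kappa\geq1$ we have $\Sigma_1(X)\ll_\kappa q^{C\kappa}X^{-\kappa}$.
\end{Thm}

\subsection{\bf Absolute convergence}

\begin{Prop}\label{P:bound}
Each $\Sigma_k(X)$ converges absolutely, even with absolute values inside the local integrals. For $X\leq1$ the sum of absolute values is $\ll_\kappa q^{C\kappa}X^\kappa$. For $X\geq1$ we have
\[
\sum_{a\in\cY_n}|\Psi'_n(x_n(a))|\ll_\kappa q^{C\kappa}X^{-\kappa}.
\]
\end{Prop}
\begin{proof}
A fixed $X$ can be absorbed in the $f_v$, so we may assume $X\leq1$ for $\Sigma_k$. We treat $\Psi'_n$ together with $\Psi_n$; it has $1/X$ in place of $X$.

\emph{Invariants.} Let $\Delta_i(x)$ be the minor of $x$ on the indices $i,\dots,n$, with $\Delta_{n+1}=1$. If $\Delta_i(x)$ is invertible for all $i>k$, then $x=u\cdot\diag(y,a_{k+1},\dots,a_n)$ for a unique $u\in U_k(E)$. The entries of $u$ and $y$ are polynomials in $x$ and these $\Delta_i^{-1}$, and $y^{-1}$ is a block of $x^{-1}$. Put
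\[
A=\vartheta(y)y^{-1},\qquad m_j(x)=eA^jy\,{}^te,
\]
and let $\Kr(y)$ be the matrix with rows $e,eA,\dots,eA^{k-1}$. Let $\cI_0$ consist of the functions $\Delta_i$ for $k\leq i\leq n$ and $(\Nm_{F'/F}\Delta_{k+1})^{2k}m_j$ for $0\leq j<2k$. They are $Q_k(E)$-invariant, polynomial in $x$ and $x^{-1}$, and homogeneous of positive degree.

For $x=x_k(a)$ with $a\in\cY_k$, one recovers $a$ from $\cI_0(x)$ by a fixed sequence of rational operations. Indeed $(m_{i+j})_{i,j<k}=\Kr(y)y\,{}^t\Kr(y)$ is invertible, so the $m_j$ give the characteristic polynomial of $A$. Since $\epsilon B=(1-A)(1+A)^{-1}$ and $2y^+=(1+A)y$, they then give all the numbers $eB^jy^+\,{}^te$. The orthogonalization of Lemma \ref{L:Jacobi} gives $a$ from these.

\emph{Finite places.} Take $R_v$ as in Lemma \ref{L:size}, and enlarge it so that it bounds $\|x\|$ on the support of $f_v$. Then $\prod_vR_v\ll q^C$. Let $x=x_k(a)$ and $D=\Nm_{F'/F}\Delta_k$. Suppose that the integrand of $\Psi_{k,v}(x)$ is non-zero at $g=m\,t\,g_0$. Then $x'=m^{-1}\cdot x$ equals $t\cdot x''$ with $\|x''\|\leq R_v^3$, and
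\[
\Delta_k(x)=\Delta_k(x'')\prod_it_i\bar t_i.
\]
As the $t_i$ are integral, we get $|\Delta_k(x)|_v\leq R_v^C$ and $\|t\|\leq R_v^C|D(x)|_v^{-1}$. Hence $\|x'\|\leq R_v^C|D(x)|_v^{-2}$.

Let $\cI$ consist of $\Delta_k$ and the functions $D^lI$ for $I\in\cI_0$, where $l$ is large in terms of $n$. Since $\cI(x)=\cI(x')$, there is a positive integer $M\ll q^C$ such that $M\cI(x)$ is integral for every $a$ which contributes.

Put $h_v(a)=\max(\|x\|_v,\|\diag(a)\|_v,\|\Kr(y)\|_v)$. Write $m^{-1}=up$ with $u\in U_k(E)$ and $p\in P_k(E)$. Then $u$ and $y'=p\cdot y$ are bounded by $(R_vh_v(a))^C$, because $x'$ is. So are
\[
p^{-1}=\Kr(y)^{-1}\Kr(y')\qquad\text{and}\qquad p=y'\,{}^t\bar p^{-1}y^{-1}.
\]
Thus $\|g\|\leq(R_vh_v(a))^C$, and $|\Psi_{k,v}(x)|\leq(R_vh_v(a))^C$.

\emph{Real places.} Here $g\mapsto f_v(g^{-1}\cdot1)$ is Schwartz. So $\Psi_{k,v}(x)=\Phi((x/X)^{1/2})$, where $\Phi$ is a right convolution of $\Phi_k$ and does not depend on $X$. We can write $\Phi(g)$ as the integral over $m\in Q_k(E)$ of a Schwartz function of $m^{-1}g$ against a character. Since $\cI(g\cdot1)$ is bounded by a power of $\|m^{-1}g\|$, we obtain
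\[
|\Psi_{k,v}(x)|\ll_\kappa\|x/X\|_v^C(1+|\cI(x/X)|_v)^{-\kappa}.
\]
For $\Phi'_n$ the integral is over $h\in H_n(E)$, of a Schwartz function of $(h^{-1}g,eh)$. Again $\cI(g\cdot1)$ is polynomially bounded in these variables, so the same estimate holds.

\emph{Summation.} Let $|a|$ be the maximum of $|\cI(x_k(a))|_v$ over the real places. For contributing $a$, the vector $M\cI(x_k(a))$ is integral and non-zero, and it determines $a$. So $|a|\geq1/M$, and there are $\ll(MT)^C$ such $a$ with $|a|\leq T$. Because $a$ is a rational function of this vector, $\prod_vh_v(a)\ll(M(1+|a|))^C$. By homogeneity the whole sum is
\[
\ll_\kappa(q/X)^C\sum_a(1+|a|)^C(1+|a|/X)^{-\kappa}\ll_\kappa q^{C\kappa}X^{\kappa-C}
\]
for large $\kappa$. This proves the proposition.
\end{proof}

\subsection{\bf Proof of Theorem \ref{T:decay}}
Group the elements $a\in\cY_k$ according to $a_{k+1},\dots,a_n$ and the characteristic polynomial of $B_{y(a)}$. Fix one class and an element $a$ of it, and let $x$ and $K$ be as in Proposition \ref{P:local}. By \eqref{E:product}, the product of the local characters $\nu_k$ is trivial on every $h\in H_k(F)$ with $\dd(h)$ totally positive. Also ${}^tP_k$ fixes $v_a$. Hence Lemma \ref{L:fibre}(b) gives
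\[
\sum_b\Psi_k(x_k(b))=\sum_{\xi\in K^+}\Psi_k(\xi x),\qquad
\sum_b\hat\Psi_k(x_k(b),v_b)=\sum_{\xi\in K^+}\hat\Psi_k(\xi^{-1}x,v_a),
\]
where $b$ runs over the class. By Propositions \ref{P:local} and \ref{P:Voronoi}, the first sum is $\gamma_k$ times the second, where the root of unity $\gamma_k$ does not depend on the class.

Now sum over the classes, which Proposition \ref{P:bound} allows. For $k<n$, formulas \eqref{E:shift} and \eqref{E:hat} give $\Sigma_k(X)=\gamma_k\Sigma_{k+1}(X)$. For $k=n$ they give
\[
|\Sigma_1(X)|=|\Sigma_n(X)|\leq\sum_{a\in\cY_n}|\Psi'_n(y(a)^{-1})|.
\]
Replacing $y$ by $y^{-1}$ replaces $A$ by ${}^tA^{-1}$. So by Lemma \ref{L:Jacobi} the matrices $y(a)^{-1}$ have $e$ as a cyclic vector and lie in distinct $P_n(F)$-orbits. As $|\Psi'_n|$ is $P_n(F)$-invariant, the last estimate of Proposition \ref{P:bound} finishes the proof.\qed

\section{\bf The twisted Asai and exterior square $L$-functions}

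Let $G_\infty=G(F\otimes\R)$, let $T^+$ be its group of positive diagonal matrices, and put $\Omega=N_\infty T^+\,{}^tN_\infty$. This set is open, so $\cS(\Omega)\subseteq\cS(G_\infty)$. For $f\in\cS(G(\A))$ put
\[
I(f)=\iint_{(N(F)\backslash N(\A))^2}\sum_{\gamma\in G(F)}f(u_1\gamma\,{}^tu_2)\psi_N(u_1u_2)^{-1}\,du_1\,du_2.
\]
If $f=f_\infty\otimes\bigotimes f_v$ with $f_\infty\in\cS(\Omega)$, only the big cell contributes, and
\begin{equation}\label{E:geometric}
I(f)=\sum_{a\in\cY_1}\Kl f_\infty(\diag a)\prod_{v<\infty}\Kl f_v(\diag a).
\end{equation}
Here $\Kl f_\infty$ is the integral over $N_\infty\times N_\infty$. Put $\cH_\infty=\prod_{v\mid\infty}\cH_v$, which is $N(F\otimes\C)\times T^+$. The two maps $\Kl$ send $\cS(\Omega)$ and $\cS(\cH_\infty)$ onto the same space $\cS(T^+)$. This links $I$ to the previous section.

\subsection{\bf The real places}
By a \emph{Bessel distribution} with parameter $\lambda$ we mean a continuous functional $\cB$ on $\cS(G_\infty)$ which has the equivariance of $I$ and infinitesimal character $\lambda$.

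\begin{Lem}\label{L:real}
{\rm(a)} Let $m(\lambda)$ be entire, Weyl invariant and rapidly decreasing in vertical strips. For every $f\in\cS(\Omega)$ there is $f'\in\cS(\Omega)$ with $\cB(f')=m(\lambda)\cB(f)$ for all Bessel distributions $\cB$.

{\rm(b)} The Bessel distribution of an irreducible generic unitary spherical representation does not vanish on $\cS(\Omega)$.
\end{Lem}
\begin{proof}
(a) On $\cS(\Omega)$ the functional $\cB$ factors through $\Kl$, and so it defines an equivariant tempered distribution $\cB'$ on $\cH_\infty$. The spaces $G_\infty$ and $\cH_\infty$, with their group actions and characters, have the same complexification. So their invariant differential operators have the same radial parts on $T^+$. Thus $\cB'$ is a joint eigenfunction of moderate growth on the Riemannian symmetric space $\cH_\infty$. By \cite{An}, $m$ is the spherical transform of a bi-invariant Schwartz function on $G(F\otimes\C)$. Convolution with it preserves $\cS(\cH_\infty)$ and multiplies $\cB'$ by $m(\lambda)$.

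(b) It is enough to treat $\GL_n(\R)$. Form the Bessel distribution of the spherical principal series with parameter $\lambda$ from the two Jacquet integrals, and let $j_\lambda$ be its restriction to $T^+$. Let $z$ run over the differences $\lambda_i-\lambda_j$ with $i<j$. Let $\cK_\lambda$ be the spherical Jacquet integral of $\GL_n(\C)$ with the same eigenvalues, multiplied by $\prod\Gamma_\C(1+z)$ and viewed as a function on $T^+\subseteq\cH$. Both are entire in $\lambda$. We claim that
\begin{equation}\label{E:cos}
j_\lambda=e^{l(\lambda)}\prod\cos(\pi z/2)\cdot\cK_\lambda
\end{equation}
for an affine function $l$. Factors of the form $e^{l(\lambda)}$ are ignored below.

We may assume that $\lambda$ is generic with all $\Re(z)>0$. By the proof of (a) and uniqueness of Whittaker functions of moderate growth (\cite[Chapter 15]{Wa}), $j_\lambda$ is a multiple of $\cK_\lambda$. The complex Jacquet integral and one of the real ones converge absolutely. Replace $\psi(x)$ by $\psi(\varrho^{1/2}x)$ in the former and by $\psi(\varrho x)$ in the latter. This translates $j_\lambda$ and $\cK_\lambda$ by the same element of $T^+$, and multiplies each by a power of $\varrho$.

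As $\varrho\to0$, both integrals tend to standard intertwining integrals. By the Gindikin-Karpelevich formula, $\cK_\lambda$ tends to $\prod\Gamma_\C(z)$ times a character of $T^+$. Composing a real Jacquet integral with the intertwining operator multiplies it by $\prod\Gamma_\R(z)/\Gamma_\R(1-z)$. So $j_\lambda$ tends, as a distribution, to this product times a character. Both limits are non-zero, so the two powers of $\varrho$ agree, and
\[
\frac{j_\lambda}{\cK_\lambda}=\prod\frac{\Gamma_\R(z)}{\Gamma_\R(1-z)\Gamma_\C(z)}=\prod\cos(\pi z/2).
\]
This is \eqref{E:cos}. For a generic unitary representation we have $|\Re(z)|<1$. Then the cosines are non-zero, and so is $\cK_\lambda$, because the complex principal series is irreducible.
\end{proof}

\subsection{\bf Isolating one representation}
Let $\Pi$ be a unitary cuspidal representation of $G(\A)$ which is spherical at the real places. Assume that all $v\notin S$ are good and that $\Pi$ is unramified there. After an imaginary twist, we may assume that $\Pi$ is trivial on the connected real split component $A_G$ of the center $Z$. Put $\Pi_s=\Pi\otimes|\det|^{s/2}$ and $d=n[F':\Q]/2$, and write $f_X(g)=f(g/X)$.

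We use the following theorem of Beuzart-Plessis, Liu, Zhang and Zhu (\cite[Theorem 1.1 and \S3]{BLZZ}). Fix a level. There is a finite sum $\sum m_j\otimes h_j$ which acts by $1$ on $\Pi$, and by $0$ on the rest of the $L^2$-spectrum with that level and central character. Here the $m_j$ are entire Weyl invariant functions of the infinitesimal character, of polynomial growth in vertical strips, and the $h_j$ are spherical Hecke operators outside $S$.

\begin{Lem}\label{L:isolate}
Let $s_0\in\C$. There are $f\in\cS(\Omega)\otimes C_c^\infty(G(\A_f))$, spherical outside $S$, and an entire function $\cM$, rapidly decreasing in vertical strips, such that $\cM(s_0)\neq0$ and
\[
I(f_X*b)=\frac1{2\pi i}\int_{\Re(s)=0}\cM(s)\,\hat b(\Pi_s)X^{ds}\,ds
\]
for every spherical Hecke operator $b$ outside $S$.
\end{Lem}
\begin{proof}
The spectral expansion of the kernel (\cite[\S4]{Ar}) writes $I$ as a sum of integrals of global Bessel distributions $\cB_\sigma$. By uniqueness of Whittaker models and Lemma \ref{L:real}(b), we can start with an $f$ for which $\cB_{\Pi_{s_0}}(f)\neq0$. The group $Z_\infty^+Z(\A_f)$ maps onto $Z(F)\backslash Z(\A)$ and preserves $\Omega$. Convolving with a suitable function on it, we keep this non-vanishing and retain only those $\sigma$ whose central character agrees with that of $\Pi$ on $Z(\A)^1$.

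Take $\sum m_j\otimes h_j$ as above for the level of $f$. We may assume that the Harish-Chandra map $G(\A)\to\operatorname{Lie}A_G$ has a constant value $\eta_j$ on the support of $h_j$. Let $\lambda_G$ be the component of $\lambda$ along $A_G$, and put
\[
m_j'(\lambda)=m_j(\lambda-\lambda_G)\,e^{-\langle\lambda_G,\eta_j\rangle}e^{\langle\lambda,\lambda\rangle}.
\]
Then $\sum m'_j\otimes h_j$ acts by a non-zero scalar on every twist of $\Pi$ by a character of $A_G$, and kills the rest of the remaining spectrum. We apply it to $f$ by Lemma \ref{L:real}(a).

If $F'$ is a field, $\cM(s)$ is now a constant multiple of $\cB_{\Pi_s}(f)$. If $F'=F\times F$, one must also integrate over the twists by $|\det g_1/\det g_2|^{iu}$. The operators $b$ used below act in the same way on all these twists, and in this case we assert the formula only for such $b$. By Fourier inversion in $u$, the integral is non-zero at $s_0$ after translating $f$ by a suitable element $(t,t^{-1})\in A_G$. The decay of $\cM$ follows by integrating by parts along $A_G$.
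\end{proof}

Let $\rho=\As$ in Case I and $\rho=\wedge^2$ in Case II.

\begin{Thm}\label{T:entire}
For every even Dirichlet character $\chi$ modulo $q$, the function $L^{S_\chi}(s,\Pi,\rho\otimes\tau\otimes\chi)$ is entire. Moreover there is a non-zero entire function $\cM$, bounded in vertical strips and independent of $\chi$, such that
\[
\cM(s)L^{S_\chi}(s,\Pi,\rho\otimes\tau\otimes\chi)\ll q^C\qquad(0\leq\Re(s)\leq8).
\]
\end{Thm}
\begin{proof}
Let $b$ be the product over $v\notin S_\chi$ of the series $b_1*b_2$ of Lemma \ref{L:chains}(b). Then $\cL(s)=\hat b(\Pi_s)$ is the $L$-function in question, multiplied in Case II by $L^{S_\chi}(\frac s2+c,\Pi\times\tau\otimes\chi)$.

Take $f$ as in Lemma \ref{L:isolate}, and replace its real components by elements of $\cS(\cH_\infty)$ with the same Kloosterman integrals. By the Dixmier-Malliavin theorem, the components at the places of $S$ are finite sums of convolutions $\beta_v*f_v$. Transposition fixes spherical functions. So \eqref{E:geometric} shows that $I(f_X*b)$ is a finite sum of sums $\Sigma_1(X)$, for data which do not depend on $\chi$. Proposition \ref{P:bound} justifies summing over the terms of $b$.

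Apply Lemma \ref{L:isolate} to each term of $b$, move the contour far to the right, and sum. Mellin inversion gives
\[
\cM(s)\cL(s)=d\int_0^\infty I(f_X*b)X^{-ds}\,\frac{dX}X
\]
for large $\Re(s)$. The contour integral also shows that $I(f_X*b)$ decays faster than any power of $X$ as $X\to0$, uniformly in $\chi$. By Theorem \ref{T:decay}, the right side is therefore entire, and it is $\ll q^C$ for $0\leq\Re(s)\leq8$. Since $s_0$ was arbitrary, $\cL$ is entire.

In Case II the extra factor is an absolutely convergent Euler product for $\Re(s)>3-2c$. Letting $c\to\infty$ gives the holomorphy, and taking $c=2$ gives the bound.
\end{proof}

\section{\bf The twisted symmetric square $L$-function}

\begin{Thm}\label{T:main}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_r(\A)$ which is spherical at the real places, and let $\tau$ satisfy {\rm(H1)} and {\rm(H2)}. Then $L^S(s,\pi,Sym^2\otimes\tau)$ is meromorphic on $\C$. There is $\delta>0$, depending only on $r$ and $[F:\Q]$, such that it is holomorphic for $\Re(s)>1-\delta$. It has no zero with $\Re(s)>1$.
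\end{Thm}

By \cite{LRS} we have $|\alpha_{v,i}|\leq q_v^\theta$ with $\theta=\frac12-\frac1{r^2+1}$. So each Euler factor below is holomorphic and non-zero for $\Re(s)>2\theta$, and there we may add or remove finitely many of them at will. We assume that $S$ contains the places above $2$ and is large enough for Theorem \ref{T:entire}. For an even Dirichlet character $\chi$ put
\[
L_\chi^+(s)=L^{S_\chi}(s,\pi,Sym^2\otimes\tau\otimes\chi),\quad
L_\chi^-(s)=L^{S_\chi}(s,\pi,\wedge^2\otimes\tau\otimes\chi),\quad
L_\chi=L_\chi^+L_\chi^-.
\]
Theorem \ref{T:entire} applies to $L_\chi^-$, and to $L_\chi$ with $F'=F\times F$. Hence $L_\chi^+$ is meromorphic.

\subsection{\bf Inequalities from base change}

\begin{Lem}\label{L:order}
Let $\Re(s_0)>2\theta$, and let $o^\pm(\chi)$ be the order of $L_\chi^\pm$ at $s_0$. Let $\omega$ be an even Dirichlet character whose order as a Hecke character of $F$ is $2m$, a power of $2$. Then
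\begin{equation}\label{E:order}
\sum_{i=0}^{m-1}\big(o^+(\chi\omega^{2i})+o^-(\chi\omega^{2i+1})\big)\geq0.
\end{equation}
If none of the $L_{\chi\omega^i}$ vanishes at $s_0$, then $\sum_{i<m}o^-(\chi\omega^{2i})=\sum_{i<m}o^-(\chi\omega^{2i+1})$.
\end{Lem}
\begin{proof}
Let $F_2\supset F_1$ be the totally real extensions of $F$ cut out by $\omega$ and $\omega^2$. By \cite{AC}, the base change $\pi_{F_2}$ is an isobaric sum of Galois conjugate unitary cuspidal representations $\Pi_j$. They are spherical at the real places. The Asai representation for $F_2/F_1$ applied to $\pi_{F_2}$ is $Sym^2\pi_{F_1}\oplus(\wedge^2\pi_{F_1}\otimes\omega)$. Hence, up to finitely many Euler factors,
\[
\prod_{i<m}L^+_{\chi\omega^{2i}}L^-_{\chi\omega^{2i+1}}
=\prod_jL(s,\Pi_j,\As\otimes\tau_{F_1}\otimes\chi)\prod_{j<l}L(s,\Pi_j\times{}^\vartheta\Pi_l\times\tau_{F_2}\otimes\chi).
\]
Conditions (H1) and (H2) are stable under twists and totally real base change. So every factor on the right is holomorphic at $s_0$, by Theorem \ref{T:entire} over $F_1$ or $F_2$. This proves \eqref{E:order}. In the situation of the last claim we have $o^+=-o^-$ for all the characters involved, and we apply \eqref{E:order} to $\chi$ and to $\chi\omega$.
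\end{proof}

\subsection{\bf Twists without zeros}
Let $Y$ be a large power of $2$, and let $\cG$ be the group of even characters modulo $Y$. It is cyclic of order $Y/4$. For a prime $\ell\equiv1\pmod4$, let $\eta_\ell$ be the Legendre symbol.

\begin{Lem}\label{L:density}
There is $\delta$ with $0<\delta<1-2\theta$, depending only on $r$ and $[F:\Q]$, with the following property. Let $t_0\in\R$, and let $\cD$ be the disc $|s-4-it_0|\leq3+\delta$. For all large $Y$ there is a prime $\ell\equiv1\pmod4$ in $[Y/2,Y]$ such that no $L_{\chi\eta_\ell}$ with $\chi\in\cG$ vanishes in $\cD$.
\end{Lem}
\begin{proof}
Suppose not. Then for arbitrarily large $Y$ there is a set $\mathcal E$ of at least $Y^{1/2}$ characters $\chi\eta_\ell$ whose $L$-functions have a zero in $\cD$. Their moduli are at most $Y^2$, and they come from distinct primitive characters. From now on $\chi$ denotes an element of $\mathcal E$.

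Write $L^S(s,\pi\times\tilde\pi)^4=\sum b(n)n^{-s}$. Then $b(n)\geq0$ and $\sum_{n\leq T}b(n)\ll_\varepsilon T^{1+\varepsilon}$. Given $\chi$, the function $L^S(s,\pi\times\tilde\pi\otimes\chi\bar\chi')$ is entire for all but $O(1)$ of the $\chi'\in\mathcal E$, because $\pi$ has finitely many self-twists. For these $\chi'$, the convexity bound on $\Re(s)=\frac12$ gives
\begin{equation}\label{E:orth}
\sum_nb(n)\chi(n)\bar\chi'(n)e^{-n/T}\ll T^{1/2}Y^C\ll TY^{-1/2}\qquad(T\geq T_0),
\end{equation}
where $T_0=Y^C$ with $C$ large.

Let $M_\chi$ be the Dirichlet series of $1/L_\chi$ truncated at $T_0$. The Satake parameters of $\tau$ have absolute value $1$. Comparing logarithms, we see that the coefficients of $L_\chi^{\pm1}$ are bounded by those of $L^S(s,\pi\times\tilde\pi)^2$. Hence
\[
R_\chi(s)=L_\chi(s)M_\chi(s)-1=\sum_{n>T_0}c(n)\chi(n)n^{-s},\qquad|c(n)|\leq b(n),
\]
with $c(n)$ independent of $\chi$. For any numbers $z_\chi$ of absolute value $1$ and $T\geq T_0$, Cauchy's inequality and \eqref{E:orth} give
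\begin{align*}
\Big(\sum_{T<n\leq2T}b(n)\Big|\sum_\chi z_\chi\chi(n)\Big|\Big)^2
&\ll T^{1+\varepsilon}\sum_{\chi,\chi'}\Big|\sum_nb(n)\chi(n)\bar\chi'(n)e^{-n/T}\Big|\\
&\ll T^{2+2\varepsilon}|\mathcal E|^2Y^{-1/2}.
\end{align*}
Summing over dyadic $T$, we find that the average of $|R_\chi(s)|$ over $\mathcal E$ is $\ll Y^{-1/4}$ for $\Re(s)\geq1+\delta$.

On the other hand, Theorem \ref{T:entire} gives $\cM(s)R_\chi(s)\ll Y^C$ for $0\leq\Re(s)\leq8$. Apply the three lines theorem to $\cM\sum z_\chi R_\chi$ on $0\leq\Re(s)\leq1+\delta$. If $\delta$ is small in terms of $C$, the average of $|\cM R_\chi|$ is $\ll Y^{-1/8}$ for $1-2\delta\leq\Re(s)\leq8$. Choose a circle around $\cD$ in this strip which avoids the zeros of $\cM$. By Cauchy's formula, the average of $\max_\cD|R_\chi|$ tends to $0$. This is impossible, since $R_\chi=-1$ at a zero of $L_\chi$.
\end{proof}

\subsection{\bf Proof of Theorem \ref{T:main}}
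Fix $\cD$ as in Lemma \ref{L:density}, and for each large $Y$ let $\eta=\eta_\ell$ be the character it provides. By the last claim of Lemma \ref{L:order} with $m=1$, the divisor of $L_\eta^-$ in $\cD$ does not depend on $Y$. Let $P$ be the monic polynomial with this divisor. We will show that $P$ has no zero in the interior of $\cD$.

Fix a point of $\cD$. The average of $o^-(\chi\eta)$ as $\chi$ runs over a subgroup $\langle\omega\rangle$ of $\cG$ equals its average over $\langle\omega^2\rangle$. This is clear if $\omega$ is trivial over $F$, and otherwise it is Lemma \ref{L:order}. Descending from $\cG$ to the trivial group, we see that the average over $\cG$ is $o^-(\eta)$. Hence
\[
\prod_{\chi\in\cG}L^-_{\chi\eta}=(Pe^h)^{|\cG|}
\]
for a holomorphic function $h$ on $\cD$. By Theorem \ref{T:entire} and the maximum principle, $\Re(h)\leq C\log Y+O(1)$ on $\cD$. At the center $\Re(h)=O(1)$. So the Borel-Carath\'eodory inequality gives $h'\ll\log Y$ on every smaller concentric disc.

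Consider the holomorphic function
\[
P'+Ph'=\frac P{|\cG|}\sum_{\chi\in\cG}\frac{(L^-_{\chi\eta})'}{L^-_{\chi\eta}}.
\]
By orthogonality, the average of the logarithmic derivatives is a Dirichlet series supported on the integers $n>1$ with $n\equiv\pm1\pmod Y$. Its coefficients are $O(n\log n)$. So $P'+Ph'\ll Y^{-1/2}$ for $|s-4-it_0|\leq1$. By the three circles theorem, $P'+Ph'$ tends to $0$ locally uniformly in the interior of $\cD$ as $Y\to\infty$.

If $P$ had a zero of order $j\geq1$ at an interior point, the $(j-1)$-st derivative of $P'+Ph'$ there would equal the value of $P^{(j)}$. This is non-zero and independent of $Y$, which is a contradiction. Thus $o^-(\eta)=0$ throughout the interior of $\cD$.

Now \eqref{E:order} with $\chi=1$ and $\omega=\eta$ gives $o^+(1)\geq0$ there. As $t_0$ varies, these discs cover the strip $1-\delta<\Re(s)\leq4$, and further to the right the Euler product converges absolutely. So $L^S(s,\pi,Sym^2\otimes\tau)$ is holomorphic for $\Re(s)>1-\delta$. Finally, for $\Re(s)>1$ the product $L_1=L_1^+L_1^-$ is an absolutely convergent Euler product, and both factors are holomorphic. Hence neither factor vanishes there.\qed

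\end{document}
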